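\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Aut}{Aut}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[subsection]
\newtheorem{exam}[defn]{Example}
\theoremstyle{plain}
\newtheorem{Prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{fact}[defn]{Fact}
\newtheorem*{asser}{Claim}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}{Corollary}
\renewcommand{\thecorx}{\Alph{corx}}

\title{Generic algebraic vector fields are strictly disintegrated}
\author{Claude}
\date{Autonomous unpublished manuscript}

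\begin{document}

\begin{abstract}
We prove that distinct non-stationary solutions of a generic polynomial vector field of degree $d\geq 2$ in dimension $n\geq 2$ are algebraically independent. This establishes, in all these dimensions and degrees, a conjecture made by Jaoui for planar vector fields of large degree.

The same conclusion holds for almost all vector fields with integer coefficients, and for generic vector fields of large degree on the complement of a smooth hyperplane section of a smooth projective variety. We also determine when two generic vector fields have algebraically related solutions.
\end{abstract}

\maketitle

\textbf{A conjecture of Jaoui.} Let $\Xi(n,d)$ be the space of complex polynomial vector fields of degree $\leq d$ on $\A^n$. An element $v$ of this space is \emph{generic} if its coefficients are algebraically independent over $\Q$. A \emph{solution} of $v$ is a tuple $\gamma$ in a differential field extension of $(\C,0)$ such that $\delta\gamma=v(\gamma)$. It is \emph{stationary} if $v(\gamma)=0$.

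Answering a question of Poizat for planar vector fields, Jaoui \cite{J1} proved that the solution set of a generic $v\in\Xi(2,d)$, $d\geq3$, is strongly minimal and disintegrated. He later extended this to all $n,d\geq 2$ \cite{J2}. These theorems reduce the study of algebraic relations between solutions to relations between two solutions, but they do not say whether such relations exist. He conjectured in \cite{J1} that, for $n=2$ and $d\gg 0$, there are none. In other words, $v$ should satisfy for every $r$ the property
\begin{center}
$(C_r)$: any $r$ distinct non-stationary solutions of $v$ are algebraically independent over $\C$.
\end{center}
Here independence refers to all the coordinates of all the solutions. We then call $v$ \emph{strictly disintegrated}. The question is raised again in \cite[Section 1.5]{J2} for all $n,d\geq 2$, together with that of the relations between different generic vector fields.

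The property $(C_1)$ goes back to Petrovskii and Landis in the plane (see \cite[Section 25]{IY}). Freitag, Jaoui and Moosa \cite{FJM} showed that $(C_2)$ implies every $(C_r)$ for autonomous equations. Duan and Nagloo \cite{DN} proved all the $(C_r)$ for classical Lotka--Volterra systems with an irrational parameter, away from their two invariant lines. For generic scalar equations with non-constant coefficients, a problem that we do not consider, see \cite{DF}. To our knowledge, $(C_2)$ was not known for a generic element of any $\Xi(n,d)$ with $n,d\geq2$. Our first result settles the conjecture in this whole range.

\begin{thmx}\label{A}
Let $n,d\geq 2$ and let $v\in\Xi(n,d)$ be generic. Then $v$ is strictly disintegrated. The structure induced over $\C$ on its set of solutions in a differentially closed field is that of an infinite set with $d^n$ named points, the zeros of $v$.
\end{thmx}

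The bound on $d$ is optimal, since for $d=1$ the midpoint of two solutions is a solution. The case $n=1$ belongs to the theory of order one equations \cite{Ros,HI}.

\medskip
\textbf{Vector fields with rational coefficients.} The theorems of \cite{J1,J2} on $\Xi(n,d)$ discard a countable union of subvarieties, which might contain every vector field defined over $\overline\Q$. The transcendence of the coefficients is in fact unnecessary.

\begin{thmx}\label{B}
Let $n,d\geq 2$.
\begin{itemize}
\item[(i)] For every number field $k\subset\C$, all the vector fields in $\Xi(n,d)(k)$ outside a thin set are strictly disintegrated. Among the vector fields with integer coefficients in $[-R,R]$, the proportion of exceptions is $O(R^{-1/2}\log R)$.
\item[(ii)] The strictly disintegrated elements of $\Xi(2,d)$ contain a dense open set for the Euclidean topology.
\item[(iii)] The system $x'=y^2$, $y'=x^2+xy+x$ is strictly disintegrated.
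\end{itemize}
\end{thmx}

\textbf{Other affine varieties.} The question in \cite{J2} concerns a second family as well. Let $X$ be a smooth irreducible complex projective variety of dimension $n\geq 2$, let $H$ be a smooth hyperplane section, and set $X_0=X\setminus H$. Let $\Xi(X_0,d)=H^0(X,T_X(dH))$ be the space of vector fields on $X_0$ with a pole of order $\leq d$ along $H$. Here \emph{generic} means generic over a fixed countable algebraically closed field of definition $k_0$ of $(X,H)$. Solutions $\gamma_1,\dots,\gamma_r$ are independent if they generate a field of transcendence degree $rn$ over $\C$.

\begin{thmx}\label{C}
For $d$ large enough, every generic $v\in\Xi(X_0,d)$ is strictly disintegrated. Two generic elements $v,w$ have dependent non-stationary solutions if and only if $w=\varphi_*v$ for an automorphism $\varphi$ of $X$ preserving $H$. This does not happen when the pair $(v,w)$ is generic.
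\end{thmx}

\textbf{Relations between different equations.} We now state two consequences of the proof of Theorem \ref{A}. The first one, with Theorems \ref{A} and \ref{C}, completes the answer to the question of \cite{J2}: both families are multidimensional and have trivial internal structure.

\begin{corx}\label{corA}
Let $v\in\Xi(n,d)$ and $w\in\Xi(m,e)$ be generic, with $n,d,m,e\geq 2$. Their solution sets are non-orthogonal if and only if $w=\varphi_*v$ for an affine isomorphism $\varphi$. They are orthogonal when the pair $(v,w)$ is generic.
\end{corx}

The second one is a statement of Ax--Lindemann type.

\begin{corx}\label{corB}
Let $n,d\geq2$, let $v\in\Xi(n,d)$ be generic, and let $\gamma_1,\dots,\gamma_r$ be non-stationary analytic solutions of $v$. Let $t_1,\dots,t_r$ be non-constant algebraic functions of $t$ on a disk where the $\gamma_i\circ t_i$ are defined. Then the $\gamma_i\circ t_i$ are algebraically independent over $\C(t)$, unless two of them are equal. If $\gamma_i\circ t_i=\gamma_j\circ t_j$, then $t_i-t_j$ is constant.
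\end{corx}

For instance, if $\gamma$ is a non-stationary solution defined near $0$, then $\gamma(t)$, $\gamma(2t)$ and $\gamma(t^2)$ are algebraically independent over $\C(t)$.

\medskip
\textbf{Singularities at infinity.} The proofs in \cite{J1,J2} use the zeros of $v$ in $\A^n$. We use instead the singular points of its foliation on the hyperplane at infinity. Call $v\in\Xi(n,d)$, with $n,d\geq2$, \emph{admissible} if:
\begin{itemize}
\item[(a)] at each singular point at infinity, the $n$ eigenvalues are linearly independent over $\Q$;
\item[(b)] no irreducible subvariety $Z\subset\A^n$ with $0<\dim Z<n$ is invariant under $v$.
\end{itemize}
Theorems \ref{A} and \ref{B} and both corollaries are deduced from the following criterion.

\begin{thmx}\label{D}
Let $v_1,\dots,v_r$ be admissible vector fields, of possibly different dimensions and degrees. Let $K$ be a differential field extension of $(\C,0)$ and let $a_1,\dots,a_r\in K^*$. Let $\gamma_1,\dots,\gamma_r$ be tuples in a differential extension of $K$, none of them algebraic over $K$, with $\delta\gamma_i=a_iv_i(\gamma_i)$. If they are algebraically dependent over $K$, then there are $i\neq j$ and an affine isomorphism $\varphi$ with complex coefficients such that
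\[\gamma_j=\varphi(\gamma_i)\quad\text{and}\quad a_i\,\varphi_*v_i=a_jv_j.\]
\end{thmx}

The idea is that an algebraic correspondence between two solutions can ramify only where one of them blows up, and (a) leaves too few ways of blowing up. As affine space is simply connected, the correspondence must be polynomial. The argument does not use the trichotomy theorem in differentially closed fields, and it reproves the theorems of \cite{J1,J2} on $\Xi(n,d)$. Theorem \ref{C} needs a different argument, a count of fixed points, and relies on \cite{CP} and \cite{J2}.

Several ingredients come from earlier work. Controlling invariant subvarieties by non-resonant singularities and by the monodromy of their eigenvalues is the method of Coutinho and Pereira \cite{CP}. Galois conjugation of singular points is used for planar foliations over $\Q$ in \cite{CM}. Leading terms and Puiseux expansions have been used to prove irreducibility and strong minimality in \cite{Ume,FJMN,DN}. We do not determine the exact set of strictly disintegrated vector fields, nor an effective bound on $d$ in Theorem \ref{C}.

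Section 1 describes the singular points at infinity, and Section 2 proves Theorem \ref{D}. In Section 3 we verify its hypotheses and obtain Theorems \ref{A} and \ref{B}. Section 4 contains the proof of Theorem \ref{C}, and Section 5 those of the corollaries.

\tableofcontents

\section{Preliminaries on singularities at infinity}

Throughout, $n,d\geq 2$, and every differential field contains $\C$ in its field of constants. A subvariety is \emph{invariant} if its ideal is stable under the derivation at hand. We use freely the following results of Seidenberg \cite{Sei}. In a Noetherian $\Q$-algebra, the radical and the minimal primes of a stable ideal are stable. The singular locus of an invariant variety is invariant.

\subsection{The foliation at infinity}
Let $v=\sum f_i\,\partial/\partial x_i\in\Xi(n,d)$, and let $v^{(j)}$ be its homogeneous part of degree $j$. Write $\PP^n=\A^n\sqcup H$. In the chart $u=1/x_1$, $z_j=x_j/x_1$ $(2\leq j\leq n)$, put $F_i(u,z)=u^df_i(1/u,z/u)$. The $F_i$ are arbitrary polynomials of degree $\leq d$, and
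\begin{equation}\label{chart}
\tilde v:=u^{d-1}v=-uF_1\frac{\partial}{\partial u}+\sum_{j\geq 2}(F_j-z_jF_1)\frac{\partial}{\partial z_j}.
\end{equation}
A change of chart multiplies $\tilde v$ by a unit. The hyperplane $H=\{u=0\}$ is invariant. When we work near a point of $H$, we permute the coordinates so that it lies in this chart.

The \emph{singular points at infinity} are the zeros of $\tilde v$ on $H$. They are the lines $\C x$ such that $v^{(d)}(x)\in\C x$. The eigenvalues of $\tilde v$ at such a point $q$ are $\lambda_1=-F_1(q)$ and the eigenvalues $\lambda_2,\dots,\lambda_n$ of the linear part $B$ of $\tilde v|_H$. We have $\lambda_1=0$ exactly when $v^{(d)}$ vanishes on the line $q$. If $\lambda_1\neq0$, the \emph{characteristic numbers} $\mu_j=\lambda_j/\lambda_1$ $(j\geq2)$ do not depend on the chart.

\begin{defn}
The point $q$ is \emph{non-resonant} if $\lambda_1,\dots,\lambda_n$ are linearly independent over $\Q$.
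\end{defn}

\subsection{Non-resonant singularities}
Let $q$ be non-resonant. By Poincar\'e's formal linearization theorem \cite[Section 4]{IY}, there are complex formal coordinates $s_1,\dots,s_n$ at $q$ with $\tilde v(s_i)=\lambda_is_i$. The monomials $s^\alpha$ have pairwise distinct eigenvalues $\langle\lambda,\alpha\rangle$, so every eigenfunction of $\tilde v$ in $\C[[s]]$ is a scalar multiple of a monomial.

\begin{lem}\label{monomial}
Let $(K,\delta)$ be a differential field and $c\in K$. Let $\delta$ act on $K[[s]]$ through the coefficients. Every ideal $I$ of $K[[s]]$ which is stable under $D=\tilde v+cu^{d-1}\delta$ is generated by monomials.
\end{lem}

\begin{proof}
Let $\m$ be the maximal ideal. Since $d\geq2$, for $b\in K$ we have
\begin{equation}\label{triang}
D(bs^\beta)\in\langle\lambda,\beta\rangle\, bs^\beta+\m s^\beta .
\end{equation}
Let $f\in I$, and let $s^\alpha$ be minimal for divisibility among the monomials occurring in $f$. As $f$ lies in the ideal generated by its minimal monomials, it suffices to prove that $s^\alpha\in I$.

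Fix $\ell>|\alpha|$ and put $\mathfrak b=(s^\alpha)+\m^\ell$. Let $P$ be the product of the commuting operators $D-\langle\lambda,\beta\rangle$ over all $\beta$ with $s^\beta\notin\mathfrak b$. By \eqref{triang}, the product of the factors with $|\beta|=j$ maps $\m^j+\mathfrak b$ into $\m^{j+1}+\mathfrak b$. Hence $Pf\in I\cap\mathfrak b$.

By \eqref{triang} and the minimality of $\alpha$, the coefficient of $s^\alpha$ in $Pf$ is its coefficient in $f$ multiplied by $\prod_\beta\langle\lambda,\alpha-\beta\rangle\neq0$. So $Pf$ is congruent modulo $\m^\ell$ to $s^\alpha$ times a unit. Thus $s^\alpha\in I+\m^\ell$ for every $\ell$, and $s^\alpha\in I$ by Krull's intersection theorem.
\end{proof}

Applying the lemma to the ideal $(u)$, we see that $u$ is a unit times $s_1$. The formal curve
\[\Gamma_q=\{s_2=\dots=s_n=0\}\]
is therefore transverse to $H$. We call it the \emph{separatrix} at $q$. It has equations $z=\zeta(u)$, and in affine coordinates it is parametrized by
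\[\theta_q(u)=(1/u,\zeta(u)/u)\in\C((u))^n.\]
Since $\tilde v$ is tangent to $\Gamma_q$, the vector $v(\theta_q)$ is a nonzero multiple of $d\theta_q/du$. So the Zariski closure of $\theta_q$ in $\A^n$ is irreducible, invariant and of positive dimension.

\subsection{Invariant subvarieties}
The next lemma is a standard application of Bott's vanishing argument \cite{Bott}.

\begin{lem}\label{bott}
Let $K\supset\C$ be an algebraically closed field. Every non-empty closed subset $W$ of $H_K$ which is invariant under $\tilde v$ contains a zero of $\tilde v$.
\end{lem}

\begin{proof}
We may take $W$ minimal. It is then irreducible and smooth, of dimension $k$ say. If $k=0$, it is a zero of $\tilde v$. Suppose that $k\geq1$ and that $\tilde v$ has no zero on $W$. Contraction with the vector field gives a surjection $\Omega^1_W\to\OO_W(d-1)$, whose kernel $\mathcal N$ is locally free of rank $k-1$.

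The hyperplane class $h\in H^1(W,\Omega^1_W)$ is represented by the cocycle $d\log(x_i/x_j)$. Its contraction is the coboundary $v^{(d)}(x_i)/x_i-v^{(d)}(x_j)/x_j$. So $h$ comes from $H^1(W,\mathcal N)$, and $h^k$ comes from $H^k(W,\Lambda^k\mathcal N)=0$. This contradicts $\deg W\neq0$.
\end{proof}

\begin{lem}\label{separatrix}
Assume that all the singular points at infinity of $v$ are non-resonant.
\begin{itemize}
\item[(i)] They form a non-empty finite set. The field $v^{(d)}$ vanishes only at the origin, and $v$ has finitely many zeros.
\item[(ii)] Every irreducible invariant subvariety $Z\subset\A^n$ of positive dimension contains some $\theta_q$. Hence $v$ is admissible if and only if every $\theta_q$ is Zariski dense.
\item[(iii)] If moreover $Z$ is a curve, its closure meets $H$ only at singular points, where it coincides formally with the separatrix. So $\deg Z$ is at most the number of singular points at infinity.
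\end{itemize}
\end{lem}

\begin{proof}
(i) Singular points exist by Lemma \ref{bott}. They are non-degenerate, hence isolated. At each of them $\lambda_1\neq0$, so $v^{(d)}$ has no nontrivial zero, and the zero set of $v$ has no point at infinity.

(ii) The set $\overline Z\cap H$ is non-empty and invariant, so it contains a singular point $q$. The ideal $\hat I$ of $\overline Z$ in $\C[[s]]$ is monomial by Lemma \ref{monomial}. By flatness of completion, $s_1$ is not a zero divisor modulo $\hat I$. So $\hat I$ contains no power of $s_1$, and $\hat I\subset(s_2,\dots,s_n)$.

(iii) Each point of the finite invariant set $\overline Z\cap H$ is singular. There $\hat I$ is radical, and its minimal primes are monomial, of dimension one, and do not contain $s_1$. Hence $\hat I=(s_2,\dots,s_n)$.
\end{proof}

\section{Algebraic relations between solutions of admissible vector fields}

\subsection{Strong minimality}

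\begin{Prop}\label{minimal}
Let $v\in\Xi(n,d)$ be admissible, let $K$ be a differential field and let $a\in K^*$. If $\gamma$ satisfies $\delta\gamma=av(\gamma)$ in an extension of $K$, then $\trdeg K(\gamma)/K$ is $0$ or $n$.
\end{Prop}

\begin{proof}
We may assume $K$ algebraically closed. Suppose that the locus $Z$ of $\gamma$ over $K$ satisfies $0<\dim Z<n$. In a chart at infinity meeting $\overline Z$, the ideal $I\subset K[u,z]$ of $\overline Z$ is the kernel of evaluation at $\gamma$. Put
\begin{equation}\label{Dop}
D=\tilde v+a^{-1}u^{d-1}\delta ,
\end{equation}
where $\delta$ acts on the coefficients. Then $(Df)(\gamma)=a^{-1}u(\gamma)^{d-1}\delta(f(\gamma))$, so $I$ is stable under $D$. As $D-\tilde v$ takes its values in $(u)$, the ideal $I+(u)$ is stable under $\tilde v$. By Lemma \ref{bott}, the non-empty set $\overline Z\cap H$ contains a singular point $q$. It is a complex point by Lemma \ref{separatrix}(i).

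By Lemma \ref{monomial}, the ideal $\hat I=I\cdot K[[s]]$ is monomial. Take a nonzero $f\in I$ and write $f=\sum e_lf_l$, where the $e_l\in K$ are linearly independent over $\C$ and the $f_l\in\C[u,z]$ are nonzero. The coordinates $s_i$ are defined over $\C$, so each monomial $s^\beta$ occurring in some $f_l$ occurs in $f$, and thus lies in $\hat I$. Hence $f_l\in\hat I\cap K[u,z]=I$.

The locus of $\gamma$ over $\C$ is therefore a proper subvariety of $\A^n$. It has positive dimension. It is invariant, because $\delta(g(\gamma))=a\cdot v(g)(\gamma)$ for $g\in\C[x]$. This contradicts admissibility.
\end{proof}

\subsection{Correspondences are polynomial}\label{setting}
In this subsection and the next, $v\in\Xi(n,d)$ and $w\in\Xi(m,e)$ are admissible, $K$ is an algebraically closed differential field, and $a,b\in K^*$. We consider tuples $x,y$ with
\[\delta x=av(x),\qquad\delta y=bw(y).\]
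We assume that neither is algebraic over $K$ and that they are algebraically dependent over $K$. By Proposition \ref{minimal}, applied over $K$, $K(x)$ and $K(y)$, the rings $K[x]$ and $K[y]$ are polynomial rings and $L=K(x,y)$ is finite over both $K(x)$ and $K(y)$. In particular $n=m$.

\begin{Prop}\label{polynomial}
We have $K[x]=K[y]$.
\end{Prop}

\begin{proof}
Let $P=(g)$ be a prime ideal of height one of $K[x]$. The quotient has transcendence degree $n-1$ over $K$, and $0<n-1<n$. So $P$ is not stable under $\delta$, by Proposition \ref{minimal}, and $\delta g\notin P$. Let $\kappa$ be an algebraic closure of the fraction field of $K[x]/P$, and consider the Taylor morphism
\[\tau:K[x]\to\kappa[[t]],\qquad f\mapsto\sum_{j\geq0}(\delta^jf\bmod P)\,\frac{t^j}{j!}.\]
It is a morphism of differential $\C$-algebras. It sends $g$ to a series of order one and the elements outside $P$ to units. So it is injective, and $\ord\circ\tau$ is the $P$-adic valuation.

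Let $\nu$ be an extension of this valuation to $L$. The field of Puiseux series over $\kappa$ is algebraically closed, so $\tau$ extends to an embedding of $L$ into it with $\nu=\ord\circ\tau$. This embedding commutes with the derivations, since $L/K(x)$ is algebraic. Thus $y(t)=\tau(y)$ satisfies
\begin{equation}\label{ode}
y'(t)=b(t)\,w(y(t)),\qquad b(t)=\tau(b)\in\kappa[[t]]^* .
\end{equation}

\begin{asser}
The coordinates of $y(t)$ have non-negative order.
\end{asser}

Suppose not. We use the chart \eqref{chart} for $w$, chosen so that $\ord u(t)>0$ and $\ord z_j(t)\geq0$. With $h=b(t)u(t)^{1-e}$, equation \eqref{ode} reads
\[u'/u=-hF_1(u,z),\qquad z_j'=h\,(F_j-z_jF_1)(u,z).\]
As $u'/u$ has order $-1$, we have $\ord h\leq-1$. As $\ord z_j'>-1$, each $(F_j-z_jF_1)(u,z)$ has positive order. So $q=(0,z(0))$ is a singular point at infinity of $w$, and in particular a complex point.

The linearizing coordinates at $q$ give Puiseux series $s_i(t)$ of positive order, with $s_i'=\lambda_ihs_i$ and $s_1(t)\neq0$. If $s_i(t)\neq0$, the coefficients of $1/t$ in $s_i'/s_i$ and $s_1'/s_1$ give
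\[\lambda_i/\lambda_1=\ord s_i/\ord s_1\in\Q.\]
By non-resonance, $s_2(t)=\dots=s_n(t)=0$. That is, $y(t)=\theta_q(u(t))$.

Now let $f\in K[y]$ be nonzero and write $f(\theta_q(u))=\sum c_ju^j\in K((u))$. Then $\tau(f)=\sum\tau(c_j)u(t)^j$. If $c_j$ is the first nonzero coefficient, the leading term of $\tau(f)$ is that of $c_ju(t)^j$. Taking quotients, we find that the residue field of $\nu$ on $K(y)$ is $K$. But the residue field of $\nu$ on $L$ is algebraic over it and contains $K[x]/P$, which has transcendence degree $n-1\geq1$. This contradiction proves the claim.

It follows that $y(t)\in\kappa[[t]]^n$. Otherwise, let $\alpha>0$ be the least non-integral exponent occurring in $y(t)$. The exponent $\alpha-1$ occurs on the left of \eqref{ode}, whereas all the non-integral exponents on the right are $\geq\alpha$. Hence $\tau(L)\subset\kappa((t))$. So $\nu$ is unramified over $P$, and $\nu(y_i)\geq0$ for all $i$.

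This holds for all $P$ and $\nu$. Thus $y$ is integral over $K[x]$, and the normalization of $\A^n_K$ in $L$ is unramified in codimension one. By purity of the branch locus \cite[Expos\'e X]{SGA}, it is a finite \'etale cover of $\A^n_K$. Affine space over an algebraically closed field of characteristic zero is simply connected, so $L=K(x)$ and $K[y]\subset K[x]$. The other inclusion follows by symmetry.
\end{proof}

\subsection{Correspondences are affine}

\begin{Prop}\label{affine}
There is an affine isomorphism $\varphi$ with complex coefficients such that $y=\varphi(x)$ and $a\varphi_*v=bw$.
\end{Prop}

\begin{proof}
By Proposition \ref{polynomial}, $y=\varphi(x)$ for a polynomial automorphism $\varphi$ over $K$. Let $\varphi^\delta$ be obtained by differentiating its coefficients. We have the polynomial identity
\begin{equation}\label{conj}
\varphi^\delta+a\,d\varphi\cdot v=b\,w\circ\varphi .
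\end{equation}
The left side has degree at most $\deg\varphi+d-1$. The right side has degree exactly $e\deg\varphi$, since $w^{(e)}$ vanishes only at the origin. So $(e-1)\deg\varphi\leq d-1$, and likewise $(d-1)\deg\varphi^{-1}\leq e-1$. Hence $d=e$ and $\varphi(x)=Mx+c$ is affine. It remains to show that $M$ and $c$ have complex entries.

The map $\varphi$ extends to an automorphism of $\PP^n_K$ preserving $H$. Let $q$ be a singular point at infinity of $v$ and let $q'=\varphi(q)$. Then $\varphi$ identifies the local rings at $q$ and $q'$ as subrings of $L$. The derivations \eqref{Dop} attached to $(v,a)$ and $(w,b)$ differ on this ring by a unit, since each is the derivation of $L$ multiplied by the $(d-1)$-th power of an equation of $H$ and by an element of $K^*$. They therefore have the same stable ideals, in the local ring and in its completion.

The maximal ideal is stable, so $q'$ is a singular point at infinity of $w$. The ideal of $\Gamma_q$ is a stable prime ideal of dimension one which contains no equation of $H$. By Lemma \ref{monomial} at $q'$, it is the ideal of $\Gamma_{q'}$. Writing $\theta$ and $\eta$ for the parametrizations of these two separatrices, we get
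\[M\theta(u)+c=\eta(\sigma(u))\]
for some $\sigma\in K[[u]]$ of order one.

Let $\partial$ be any $\C$-linear derivation of $K$, acting on series through the coefficients, and let a dot denote $d/du$. Since $\theta$ and $\eta$ have complex coefficients,
\[M^\partial\theta+c^\partial=\sigma^\partial\,\dot\eta(\sigma),\qquad M\dot\theta=\dot\sigma\,\dot\eta(\sigma).\]
So the affine vector field $\xi(x)=M^{-1}(M^\partial x+c^\partial)$ satisfies $\xi(\theta)=(\sigma^\partial/\dot\sigma)\,\dot\theta$, and $\xi\wedge v$ vanishes at $\theta$. By admissibility, the coordinates of $\theta$ are algebraically independent over $\C$, and hence over $K$ by linear disjointness. Thus $\xi\wedge v=0$ identically.

The components of $v$ have no common factor, since $v$ has finitely many zeros and $n\geq2$. So $\xi$ is a polynomial multiple of $v$, and $d\geq2$ forces $\xi=0$. The entries of $M$ and $c$ are killed by every derivation of $K/\C$, so they lie in $\C$. Then \eqref{conj} says that $a\varphi_*v=bw$.
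\end{proof}

\subsection{Proof of Theorem \ref{D}}
We may assume that every proper subfamily of $\gamma_1,\dots,\gamma_r$ is algebraically independent over $K$. By Proposition \ref{minimal}, $r\geq2$. Let $K'$ be the algebraic closure of the differential field $K(\gamma_3,\dots,\gamma_r)$. Neither $\gamma_1$ nor $\gamma_2$ is algebraic over $K'$, and they are dependent over $K'$. Apply Proposition \ref{affine} over $K'$. \qed

\section{Strict disintegration of polynomial vector fields}

\subsection{Rigid vector fields}

\begin{defn}
A vector field $v$ on $\A^n$ is \emph{rigid} if the identity is the only affine automorphism $\varphi$ with $\varphi_*v\in\C v$.
\end{defn}

An admissible vector field has finitely many zeros, so its non-stationary solutions are exactly those which are not algebraic over $\C$. By Theorem \ref{D} with $K=\C$, \emph{an admissible rigid vector field is strictly disintegrated}.

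At a singular point at infinity with $\lambda_1\neq0$, put $\operatorname{tr}(q)=\mu_2+\dots+\mu_n$.

\begin{lem}\label{rigid}
Let $v\in\Xi(n,d)$. Assume that $v^{(d)}$ vanishes only at the origin, that the singular points at infinity contain a projective frame of $H$, and that $\operatorname{tr}$ takes distinct values at distinct singular points. Assume also that $v^{(d-1)}$ is not a directional derivative $\partial_pv^{(d)}$, $p\in\C^n$. Then $v$ is rigid.
\end{lem}

\begin{proof}
Suppose that $\varphi_*v=\rho v$. Then $\varphi$ permutes the singular points at infinity and preserves $\operatorname{tr}$. So it fixes each of them, and its linear part is a scalar $\alpha$. The terms of degree $d$ give $\rho=\alpha^{1-d}$.

If $\alpha\neq1$, then $\varphi$ is a homothety with some centre $p$. It multiplies the part of degree $d-1$ of $v(p+x)$ by $\alpha^{2-d}\neq\rho$. Hence this part, $v^{(d-1)}+\partial_pv^{(d)}$, is zero, which is excluded. So $\varphi$ is a translation by some $c$, and the terms of degree $d-1$ give $\partial_cv^{(d)}=0$. Then $v^{(d)}(c)=v^{(d)}(0)=0$, so $c=0$.
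\end{proof}

\subsection{Zariski-open conditions}
We view $S=\Xi(n,d)$ as an affine space over $\Q$, and put $N=(d^n-1)/(d-1)\geq3$. Let $\mathcal I\subset S\times H$ be the variety of pairs $(v,q)$ where $q$ is a singular point at infinity of $v$. It is a vector bundle over $H$, so it is geometrically irreducible, and $\dim\mathcal I=\dim S$. A proper closed subset of $\mathcal I$ therefore has a non-dense image in $S$. Over the chart \eqref{chart}, $\lambda_1$ and the entries of $B$ are part of a system of linear coordinates on the fibres of $\mathcal I\to H$.

\begin{lem}\label{open}
There is a non-empty Zariski-open set $U\subset S$, defined over $\Q$, such that every $v\in U(\C)$ has the following properties.
\begin{itemize}
\item[(i)] It has exactly $N$ singular points at infinity, all in the chart \eqref{chart}. At each of them the eigenvalues are nonzero and distinct.
\item[(ii)] The numbers $\operatorname{tr}(q)$ are pairwise distinct, and $v$ is rigid.
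\item[(iii)] If $q$ is non-resonant, the Zariski closure of $\theta_q$ is not a curve of degree $\leq N$.
\end{itemize}
\end{lem}

\begin{proof}
(i) The singular points at infinity of $v_0=\sum x_i^d\,\partial/\partial x_i$ are the $N$ points whose homogeneous coordinates can be taken to be zeros or $(d-1)$-th roots of unity. At a point with $k$ nonzero coordinates, the characteristic numbers are $1-d$, repeated $k-1$ times, and $1$, repeated $n-k$ times. These points are non-degenerate, so the proper map $\mathcal I\to S$ is finite \'etale of degree $N$ over a neighbourhood of $v_0$. The other conditions in (i) hold on a dense open subset of $\mathcal I$.

(ii) The singular points of $v_0$ contain a projective frame, so the same is true on a neighbourhood of $v_0$. The triples $(v,q,q')$, where $q\neq q'$ are singular points at infinity of $v$, form a vector bundle over the complement of the diagonal in $H^2$. This is an irreducible variety of dimension $\dim S$. The function $\operatorname{tr}(q)-\operatorname{tr}(q')$ is not identically zero on it, as we see from $v_0$ and the points $[1:0:\dots:0]$ and $[1:\dots:1]$. So the traces are distinct on a dense open subset of $S$. Finally, the homogeneous vector fields of degree $d-1$ form a space of dimension at least $n^2>n$. The last hypothesis of Lemma \ref{rigid} thus holds on a dense open set too.

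(iii) The series $\zeta$ is the solution of
\begin{equation}\label{zeta}
-uF_1(u,\zeta)\,\dot\zeta_j=F_j(u,\zeta)-\zeta_jF_1(u,\zeta)\quad(j\geq2),\qquad\zeta(0)=z(q).
\end{equation}
Its coefficient of $u^l$ is obtained from the previous ones by inverting the matrix $l\lambda_1-B$. So the coefficients of $\zeta$ are rational functions on $\mathcal I$, defined over $\Q$. They are regular wherever all these matrices are invertible, and in particular at non-resonant points.

Consider the point of $\mathcal I$ given by $F_1=1$, $F_j=(2+u)z_j+u$ and $z(q)=0$. Here $\lambda_1=-1$ and $B$ is the identity, so all the matrices are invertible. The solution of \eqref{zeta} is
\[\zeta_j=(1-u-e^{-u})/u,\]
which is transcendental over $\C(u)$. Hence the series $u^i\zeta_2^{\,j}$ with $i+j\leq N$ are linearly independent at this point, and some maximal minor of their matrix of coefficients is a nonzero rational function on $\mathcal I$. Shrink $U$ so that this minor is regular and nonzero above $U$. If $\theta_q$ lay on a curve of degree $\leq N$, projecting to the $(u,z_2)$-plane would give a linear relation between these series.
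\end{proof}

\subsection{A Galois-theoretic criterion}
Let $T$ be the variety of tuples $(v,q,\mu_2,\dots,\mu_n)$, where $v\in U$, $q$ is a singular point at infinity of $v$, and $\mu_2,\dots,\mu_n$ is an ordering of its characteristic numbers. It is a finite cover of $U$, defined over $\Q$. The variety of matrices of size $n-1$ with an ordering of their eigenvalues is irreducible, since it is an image of the product of $\mathrm{GL}_{n-1}$ with the space of upper triangular matrices. The description of $\mathcal I$ above then shows that $T$ is geometrically irreducible.

\begin{Prop}\label{galois}
Let $k$ be a subfield of $\C$ and $v\in U(k)$. If the fibre $T_v$ is irreducible over $k$, then $v$ is admissible and rigid.
\end{Prop}

\begin{proof}
Rigidity is part of Lemma \ref{open}. The group $\Aut(\C/k)$ acts transitively on $T_v$. So it is transitive on the singular points at infinity, and the stabilizer $G$ of such a point $q$ induces every permutation of $\mu_2,\dots,\mu_n$.

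Suppose that $m_1+\sum_{j\geq2}m_j\mu_j=0$ with $m_i\in\Q$. The $\mu_j$ are distinct, so applying transpositions gives $m_2=\dots=m_n$. If this number were nonzero, $\operatorname{tr}(q)$ would be rational, hence equal at all $N$ singular points. This contradicts Lemma \ref{open}(ii). So all the $m_i$ vanish, and $q$ is non-resonant.

By Lemma \ref{separatrix}(ii), it remains to show that the prime ideal $I\subset\C[u,z]$ of polynomials vanishing on $\Gamma_q$ is zero. Suppose it is not. It is stable under $\tilde v$, so $\hat I=I\cdot\C[[s]]$ is a monomial ideal contained in $(s_2,\dots,s_n)$.

The group $G$ acts on $\C[[u,z-z(q)]]$ through the coefficients, and this action commutes with $\tilde v$. It fixes $\lambda_1$ and induces every permutation of $\lambda_2,\dots,\lambda_n$. Up to scalars, it therefore fixes $s_1$ and induces every permutation of $s_2,\dots,s_n$. In particular it preserves $I$ and $\hat I$.

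Choose a nonzero $f\in I$ of minimal degree. Some partial derivative of $f$ is not in $I$, so $f\notin(s_2,\dots,s_n)^2$. Hence $f$ involves a monomial $s_1^ls_j$ with $j\geq2$, and this monomial lies in $\hat I$. Since $u\notin I$, the element $s_1$ is not a zero divisor modulo $\hat I$, so $s_j\in\hat I$. Applying $G$ gives $\hat I=(s_2,\dots,s_n)$. The Zariski closure of $\theta_q$ is then a curve. Its degree is at most $N$ by Lemma \ref{separatrix}(iii), contradicting Lemma \ref{open}(iii).
\end{proof}

\subsection{Proof of Theorem \ref{A}}
Let $v$ be generic, and let $k$ be the field generated by its coefficients. Then $v$ is the generic point of $U$, and $T_v$ is the generic fibre of the irreducible cover $T\to U$. By Proposition \ref{galois}, $v$ is admissible and rigid, hence strictly disintegrated. It has $d^n$ zeros by B\'ezout's theorem.

By quantifier elimination in differentially closed fields, the type over $\C$ of a tuple of solutions is determined by the polynomial equations that it satisfies. By strict disintegration, these are determined by the conditions $\gamma_i=\gamma_j$ and $\gamma_i=p$, where $p$ is a zero of $v$. This gives the description of the induced structure. \qed

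\subsection{Proof of Theorem \ref{B}}
(i) As $T$ is irreducible over $k$, the points $v\in U(k)$ with $T_v$ reducible over $k$ form a thin set \cite[Section 3.3]{Ser}. The complement of $U$ is also thin. Outside these sets, Proposition \ref{galois} applies. The estimate is Cohen's theorem: a thin subset of $\Q^\ell$ has $O(R^{\ell-1/2}\log R)$ integer points in $[-R,R]^\ell$ \cite[Section 3.4]{Ser}.

(ii) Let $n=2$, and let $v\in U(\C)$ have only irrational characteristic numbers. By Lemma \ref{separatrix} and Lemma \ref{open}(iii), $v$ has no invariant curve. So it is admissible, and it is rigid. The function $\mu_2$ is non-constant on $\mathcal I$, so the vector fields in $U(\C)$ with no real characteristic number form a dense open set.

(iii) Here $F_1=z^2$ and $F_2=1+z+u$, and the point $[0:1]$ is not singular. The singular points at infinity are the three roots of the irreducible polynomial $z^3-z-1$. Their characteristic numbers $3-z^{-2}$ are irrational and distinct. The linear part $(0,x)$ is not of the form $\partial_pv^{(2)}=(2p_2y,\;p_1(2x+y)+p_2x)$. So $v$ is rigid by Lemma \ref{rigid}.

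Suppose that $v$ has an invariant curve. By Lemma \ref{separatrix} and Galois conjugation, all three separatrices are algebraic, and the union of their closures is an invariant cubic meeting $H$ at the three singular points. Write its equation as $f=f_3+f_2+f_1+f_0$, with
\[f_3=x^3+x^2y-y^3,\qquad f_2=\alpha x^2+\beta xy+\varepsilon y^2.\]
Since $v^{(2)}(f_3)=xf_3$, we have $v(f)=(x+c)f$ for some $c\in\C$. The terms of degree three give
\[\beta+1=\alpha+c,\qquad 2\varepsilon=c,\qquad 2\alpha+\varepsilon=3,\qquad\beta=-c,\]
so $c=-2/7$. The coefficient of $xy$ gives $2\varepsilon=c\beta$, that is, $c=-c^2$. This is a contradiction, so $v$ is admissible. \qed

\section{Vector fields on the complement of a hyperplane section}

In this section $X$, $H$ and $k_0$ are as in the introduction. The divisor $H$ is no longer invariant, so the argument of Section 2 does not apply. For $v\in\Xi(X_0,d)$ and a local equation $h$ of $H$, we write $\tilde v=h^dv$.

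\subsection{Generic vector fields of large degree}
We use two known results.

\begin{fact}[{\cite[Theorem 1.1]{CP}}]\label{CPfact}
For $d$ large and $v\in\Xi(X_0,d)$ generic, no irreducible subvariety of $X$ of dimension strictly between $0$ and $n$ is invariant under $\tilde v$.
\end{fact}

\begin{fact}[{\cite[Theorem B]{J2}}]\label{Jfact}
For $d$ large, let $\gamma_1,\dots,\gamma_r$ be non-stationary solutions of generic elements of $\Xi(X_0,d)$. If $\trdeg\C(\gamma_1,\dots,\gamma_r)/\C<rn$, then $\trdeg\C(\gamma_i,\gamma_j)/\C=n$ for some $i\neq j$.
\end{fact}

Both are stated in the references outside a countable union of proper subvarieties. They hold for all generic vector fields, since these are conjugate under $\Aut(\C/k_0)$.

For $d$ large, the sections of $T_X(dH)$ realize arbitrary $1$-jets at any two distinct points. So the zeros of a generic $\tilde v$ are simple and lie in $X_0$. Their number is
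\begin{equation}\label{zeros}
N_d=\int_Xc_n(T_X(dH))=d^nH^n+O(d^{n-1}).
\end{equation}
The triples $(v,p,p')$, where $p\neq p'$ are zeros of $v$ in $X_0$, form an irreducible variety of the same dimension as $\Xi(X_0,d)$, on which the linear parts at $p$ and $p'$ are arbitrary. If $v$ is generic, then $(v,p,p')$ is a generic point of this variety. Hence:
\begin{center}
$(*)$\quad the $2n$ eigenvalues of $v$ at two distinct zeros are algebraically independent over $k_0$.
\end{center}

\subsection{Correspondences preserve an ample class}
Let $d$ be large and let $v,w\in\Xi(X_0,d)$ be generic. A \emph{correspondence} from $v$ to $w$ is an irreducible subvariety $Z\subset X\times X$ of dimension $n$ which dominates both factors and is invariant under the product vector field on $X_0\times X_0$. We fix one. Let $\tilde Z$ be its normalization, with projections $\pi_1$ and $\pi_2$.

\begin{lem}\label{fibres}
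The fibre of $Z$ over a zero $p$ of $v$ is a finite set of zeros of $w$, and symmetrically.
\end{lem}

\begin{proof}
Let $x,y$ denote the two factors. Locally on $X_0\times X$, the vector field $h(y)^dv(x)+\tilde w(y)$ is regular. It leaves both $Z$ and $\{p\}\times X$ invariant, and it induces $\tilde w$ on the latter. So the fibre is invariant under $\tilde w$. It has dimension less than $n$, and Fact \ref{CPfact} applies.
\end{proof}

\begin{lem}\label{polarized}
Let $A=dH-K_X$. The divisors $\pi_1^*A$ and $\pi_2^*A$ are linearly equivalent.
\end{lem}

\begin{proof}
The vector fields $v$ and $w$ lift to the same rational vector field $\delta$ on $\tilde Z$. Let $\mathcal G$ be the foliation that it defines, and let $E$ be a prime divisor of $\tilde Z$. At a general point $e$ of $E$, both $\tilde Z$ and $E$ are smooth and $\mathcal G$ is regular. By Lemma \ref{fibres}, $\pi_1(e)$ is not a zero of $\tilde v$. So $\tilde v$ has independent holomorphic first integrals $g_1,\dots,g_{n-1}$ near $\pi_1(e)$, and the $g_j\circ\pi_1$ are first integrals of $\mathcal G$. The same holds for $\pi_2$ and $\tilde w$.

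The divisor $E$ is not invariant under $\mathcal G$. Otherwise, as $(\pi_1,\pi_2)$ is finite, one of the projections, say $\pi_1$, would be non-constant on the general leaves in $E$. It would map them onto open pieces of leaves of $\tilde v$. Then $\pi_1(E)$ would be a proper invariant subvariety of positive dimension, contrary to Fact \ref{CPfact}.

We can thus choose coordinates $(t,z)$ at $e$ in which $E=\{t=0\}$ and $\mathcal G$ is generated by $\partial/\partial t$. The nonzero form $\pi_1^*(dg_1\wedge\dots\wedge dg_{n-1})$ depends only on $z$, so it does not vanish along $E$.

Let $\omega$ be a nonzero rational $n$-form on $X$, and take $A=dH-\operatorname{div}\omega$. Near $\pi_1(e)$, the contraction $\iota_v\omega$ is the product of $dg_1\wedge\dots\wedge dg_{n-1}$ with a local equation of $-A$. So the order of $\pi_1^*\iota_v\omega$ along $E$ is the coefficient of $E$ in $-\pi_1^*A$. The same is true of $\pi_2^*\iota_w\omega$ and $-\pi_2^*A$. These two forms are $\iota_\delta\pi_1^*\omega$ and $\iota_\delta\pi_2^*\omega$. Their ratio is therefore a rational function, and its divisor is $\pi_2^*A-\pi_1^*A$.
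\end{proof}

\subsection{Counting fixed points}

\begin{Prop}\label{diagonal}
For $d$ large and $v$ generic, the diagonal $\Delta$ is the only correspondence from $v$ to $v$.
\end{Prop}

\begin{proof}
Let $Z$ be such a correspondence and let $m=\deg\pi_1$.

\begin{asser}
For every zero $p$ of $v$, the point $(p,p)$ lies on $Z$ with multiplicity $m$.
\end{asser}

Let $(p,p')\in Z$. By Lemma \ref{fibres}, $p'$ is a zero of $v$. Choose formal linearizing coordinates $s_j$ at $p$ and $s_j'$ at $p'$, with eigenvalues $\lambda_j$ and $\lambda_j'$, taking the same coordinates if $p=p'$. Let $R$ be the quotient of the completed local ring of $Z$ at $(p,p')$ by a minimal prime. It is a domain of dimension $n$, and it inherits the derivation $\delta$. By Lemma \ref{fibres} it is finite over both $\C[[s]]$ and $\C[[s']]$, so it contains both. In particular $s_j'\neq0$ in $R$.

Let $Y^\ell+c_1Y^{\ell-1}+\dots+c_\ell$ be the minimal polynomial of $s_j'$ over $\C[[s]]$. All the conjugates of $s_j'$ satisfy $\delta Y=\lambda_j'Y$, so $\delta c_i=i\lambda_j'c_i$. Since $c_\ell\neq0$, the number $\ell\lambda_j'$ is an integral combination of $\lambda_1,\dots,\lambda_n$. By $(*)$, this forces $p'=p$. Each $c_i$ is then a scalar multiple of $s_j^i$. So $s_j'/s_j$ is algebraic over $\C$, hence constant, and $R=\C[[s]]$.

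Thus $(p,p)$ is the only point of $Z$ over $p$, and each formal branch of $Z$ at this point is smooth and of degree one over the first factor. The first projection is finite of degree $m$ over a neighbourhood of $p$, so there are $m$ branches. This proves the claim.

Suppose that $Z\neq\Delta$. The set $Z\cap\Delta\cap X_0^2$ is a proper invariant closed subset of $X_0$, so it is finite by Fact \ref{CPfact}. Choose sections $\sigma_0,\dots,\sigma_n$ of $\OO(H)$ such that the functions $\sigma_i/\sigma_0$ are \'etale coordinates at all the zeros of $v$. The $n$ equations
\[\sigma_0(x)\sigma_i(y)-\sigma_i(x)\sigma_0(y)=0\qquad(1\leq i\leq n)\]
define $\Delta$ near each point $(p,p)$. They are linear in the Segre embedding of $X\times X$. So the $N_d$ points $(p,p)$ are isolated in a section of $Z$ by a linear space of codimension $n$. By the refined B\'ezout theorem \cite[Sections 12.3 and 12.4]{Ful}, the sum of the multiplicities of $Z$ at such points is at most $\deg Z$. With $h_i=\pi_i^*H$, we obtain
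\[mN_d\leq(h_1+h_2)^n .\]

Fix $c>0$ such that $cH+K_X$ and $cH-K_X$ are ample, and assume $d\geq3c$. By Lemma \ref{polarized},
\[(d+c)h_1-(d-c)h_2\sim\pi_1^*(cH+K_X)+\pi_2^*(cH-K_X)\]
is nef. As $d+c\leq2(d-c)$, the class $2h_1-h_2$ is nef. The classes $h_1$ and $h_2$ are nef too, so
\[(h_1+h_2)^n\leq(3h_1)^n=3^nmH^n.\]
Hence $N_d\leq3^nH^n$. This contradicts \eqref{zeros} once $d$ exceeds a bound depending only on $(X,H)$.
\end{proof}

\subsection{Proof of Theorem \ref{C}}
By Fact \ref{CPfact}, a non-stationary solution of a generic vector field is a generic point of $X$ over $\C$. If distinct non-stationary solutions of $v$ were dependent, Fact \ref{Jfact} would give two of them whose locus is a correspondence from $v$ to $v$ other than $\Delta$. So $v$ is strictly disintegrated by Proposition \ref{diagonal}.

Now suppose that $x$ and $y$ are dependent non-stationary solutions of $v$ and $w$. By Fact \ref{Jfact}, their locus is a correspondence $Z$. The conjugates of $y$ over $\C(x)$ are solutions of $w$, and any two of them are dependent. By the first part they coincide, so $\pi_1$ is birational. By symmetry, so is $\pi_2$.

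The divisor $A$ is ample and $(\pi_1,\pi_2)$ is finite, so $\pi_1^*A+\pi_2^*A$ is ample. By Lemma \ref{polarized}, each $\pi_i^*A$ is ample. Hence each $\pi_i$ is finite and birational, and therefore an isomorphism. The automorphism $\varphi=\pi_2\circ\pi_1^{-1}$ sends $v$ to $w$, so it preserves their polar divisor $dH$. The converse is clear.

Finally, if $(v,w)$ is generic, then $(*)$ holds for $w$ over $k_0(v)$. The eigenvalues of $w$ at its zeros then differ from those of $v$, and no such $\varphi$ exists. \qed

\section{Two consequences of Theorem \ref{D}}

\subsection{Orthogonality}
We prove Corollary \ref{corA}. The vector fields $v$ and $w$ are admissible by the proof of Theorem \ref{A}. Their solution sets are non-orthogonal exactly when, over some differential field $K$, there are solutions of $v$ and $w$ which are non-algebraic and dependent. By Theorem \ref{D}, this implies $w=\varphi_*v$ for an affine isomorphism $\varphi$. Conversely, such a $\varphi$ is a definable bijection between the solution sets.

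If $w=\varphi_*v$, then $(n,d)=(m,e)$ and $w$ lies in the orbit of $v$ under the affine group. This orbit is defined over the field of coefficients of $v$, and its dimension is at most $n^2+n<\dim\Xi(n,d)$. So the pair $(v,w)$ is not generic. \qed

\subsection{Algebraic changes of time}
We prove Corollary \ref{corB}. Let $K=\C(t,t_1,\dots,t_r)$ with the derivation $d/dt$, and put $y_i=\gamma_i\circ t_i$. Then $y_i'=t_i'\,v(y_i)$ with $t_i'\in K^*$. The locus of $y_i$ over $\C$ is invariant and of positive dimension, so it is $\A^n$. Since $n\geq2$ and $\trdeg K/\C=1$, the tuple $y_i$ is not algebraic over $K$.

If the $y_i$ are dependent over $\C(t)$, Theorem \ref{D} gives $i\neq j$ and an affine map $\varphi$ with $y_j=\varphi(y_i)$ and $t_i'\,\varphi_*v=t_j'\,v$. Thus $\varphi_*v\in\C v$. As $v$ is rigid, $\varphi$ is the identity and $y_i=y_j$. Finally, $y_i=y_j$ implies $t_i'=t_j'$ by differentiation. \qed

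\medskip
This proof uses only admissibility and rigidity. So Corollary \ref{corB} also holds for the vector fields obtained in the proof of Theorem \ref{B}.

\end{document}
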